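# The half-gcd algorithm with a parameter: bivariate resultants in almost linear time

Claude

*Autonomous unpublished manuscript*

We show that the resultant of two bivariate polynomials can be computed in almost linear time, over any field and without any genericity assumption. The algorithm is of Las Vegas type. It also yields the Smith form of the Sylvester matrix and the gcds of all specializations of the two polynomials.

## 1. Introduction

For polynomials with coefficients in a field $\mathbb K$, gcds and resultants can be computed in softly linear time by the half-gcd algorithm of Knuth, Schönhage, Moenck, and Brent–Gustavson–Yun [6, chapter 11]. Only logarithmic and constant factors remain to be gained there, and the constants were lowered considerably by van der Hoeven [8]. As soon as the coefficients depend on a parameter, the half-gcd algorithm is far from linear. This is the case that matters for elimination theory.

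Let $P,Q\in\mathbb K[x,y]$, and let $n\ge1$ and $d\ge 1$ be their maximal degrees in $x$ and in $y$. The *Sylvester matrix* $S\in\mathbb K[y]^{2n\times 2n}$ represents the map $(u,v)\mapsto uP+vQ$, where $\deg_x u,\deg_x v<n$. We put

$$R:=\det S,\qquad N:=2nd.$$

Thus $R$ is the resultant in $x$. (If the two degrees in $x$ differ, one divides by a power of a leading coefficient to get the usual one.) The input and the output have size $O(N)$. However, running the half-gcd algorithm for $N+1$ values of $y$ costs $\tilde O(n^2d)$.

It is a long-standing problem to remove the extra factor $n$; see [14, 20]. Table 1 lists the main partial answers. Over finite fields, an almost linear bound is also known when one of the polynomials does not involve $y$ [7]. For general inputs, we know of no published improvement on $\tilde O(n^2d)$ by a power of $n$, even over finite fields.

| | Inputs | Field | Output | Cost |
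|---|---|---|---|---|
| Half-gcd [6] | all | any | $R$ | $\tilde O(n^2d)$ |
| Villard [19] | generic | any | $R$ | $(n^{2-1/\omega}d)^{1+o(1)}$ |
| Pernet–Signargout–Villard [16] | generic, $d=O(n^{1/3})$ | any | $R$ | $O(n^{1.458}d)$ |
| van der Hoeven–Lecerf [9] | generic for the total degree | finite | $R$ | almost linear bit cost |
| Villard [20] | all coprime | finite | largest invariant factor of $S$ | almost linear bit cost |
| Theorem 1 | all | any | $R$, Smith form of $S$ | $(nd)^{1+o(1)}$ |

**Table 1.** Algorithms for bivariate resultants; $\omega$ is the exponent of matrix multiplication.

**THEOREM 1.** *Over any field $\mathbb K$, there is a Las Vegas algorithm that computes $R$ and, if $R\neq0$, the Smith normal form of $S$. Its expected number of operations in $\mathbb K$ is*

$$N\exp\bigl(O(\sqrt{\log N\log\log N})\bigr)=N^{1+o(1)}. \tag{1}$$

The same computation solves the gcd problem for all values of the parameter at once. Write $a_0,a_1,\ldots$ for the invariant factors of $S$, ordered so that $a_{i+1}\mid a_i$. Let $\tau_k$ be the largest monic divisor of $a_{k-1}$ that is coprime to $a_k$.

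**THEOREM 2.** *Assume that $R\ne0$ and that $P$ is monic of degree $n$ in $x$. Within the bound (1), we may compute, for all $k\le n$ with $\tau_k\ne1$, a monic $G_k\in(\mathbb K[y]/(\tau_k))[x]$ of degree $k$ that generates the ideal $(P,Q)$ of this ring. Every root $c\in\bar{\mathbb K}$ of $R$ is a root of exactly one $\tau_k$, and then*

$$\gcd(P(x,c),Q(x,c))=G_k(x,c).$$

The closest earlier work is [20], and we keep its framework. One computes in $A:=\mathbb K[x,y]/(P,Q)$ and obtains invariants from power projections, as in Shoup's method [17]. These projections are reduced to multivariate multipoint evaluation, following Kedlaya and Umans [12]. That framework has two limitations: it produces a single invariant factor, and the evaluation step needs a finite field.

Section 3 removes the second limitation. We deform a grid into the given evaluation points, one coordinate at a time. Working with truncated power series around a special input is Strassen's device for avoiding divisions [18]. A deformation was also used by Andrews, Kumar, and Rai [1] to bound the border complexity of related problems. Here the answer has very small degree in the deformation parameter, so it can be computed exactly.

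Section 4 removes the first limitation. We run the half-gcd algorithm on a sequence with values in $\mathbb K(y)/\mathbb K[y]$. After a randomization, this sequence is normal and the denominator of the $j$-th pivot is $a_j$. Since $\deg a_j\le N/(j+1)$, the precision in $y$ drops as the number of steps grows. This degree bound is a familiar tool for Smith forms [5], and randomizing to obtain a generic profile of minors is in the spirit of [11]. Section 5 deduces the two theorems.

Some questions remain open. Our method does not improve the logarithmic factors for univariate gcds, and the overhead in (1) is too large for us to claim any practical gain. We do not know how to avoid randomization. Nor do we know how to compute an arbitrary subresultant coefficient within the same bound.

## 2. Preliminaries

### 2.1. The complexity model

We count arithmetic operations and zero tests in $\mathbb K$. We may assume that $N$ exceeds any fixed constant. We also assume given a subset $\Omega\subseteq\mathbb K$ of at least $8N^2$ elements, which we can enumerate and sample at unit cost. If $\mathbb K$ is too small, we pass to an extension of degree $O(\log N)$. This costs a polylogarithmic factor and does not change the outputs.

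Throughout the paper we set

$$b:=\bigl\lceil\exp\sqrt{\log N\log\log N}\,\bigr\rceil,$$

and we write $X\preccurlyeq Y$ for $X\le b^{O(1)}Y$. So (1) says that the cost is $\preccurlyeq N$.

The following operations take softly linear time [6]:

- multiplication of dense polynomials;
- univariate division, Taylor shifts, multipoint evaluation, interpolation, and remainder trees;
- univariate extended gcds, resultants, and rational reconstruction;
- bivariate gcds, in the Las Vegas sense.

We also use the transposition principle [3, Theorem 13.20]. It states that a linear straight-line program for a linear map yields one for the transposed map. The cost is the same, up to a term linear in the dimensions.

### 2.2. Regular pairs and normal forms

Homogenize $P$ and $Q$ to forms of bidegree $(n,d)$ on $\mathbb P^1\times\mathbb P^1$. We call the pair *regular* if these forms have no common zero with $x=\infty$ or $y=\infty$. We assume regularity until the end of section 4. Put $I:=(P,Q)$ and $A:=\mathbb K[x,y]/I$. By Bézout's theorem, $\dim_{\mathbb K}A=N$.

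The next lemma is essentially [20, Proposition 3.1]. We include a short proof.

**LEMMA 3.** *The monomials $x^iy^j$ with $i<2n$ and $j<d$ form a basis of $A$. For polynomials $f$ with $\deg_xf<k$ and $\deg_yf<l$, the normal form of $f$ in this basis can be computed by a linear straight-line program. This program can be constructed and run in time $\tilde O((k+n)(l+d))$.*

**Proof.** The point $(\infty,\infty)$ is not a common zero, so we may assume that $x^ny^d$ occurs in $P$. Consider $p:=P/x^n$ and $q:=Q/x^n$ in $\mathbb K[[x^{-1}]][y]$. The leading coefficient of $p$ is a unit. By regularity, $p$ and $q$ are coprime modulo $x^{-1}$. Hence $q$ is invertible modulo $p$, and Newton's method gives the inverse to any precision. Define

$$v:=(x^{-n}fq^{-1})\operatorname{rem}p,\qquad u:=(x^{-n}f-vq)/p,$$

so that $f=uP+vQ$. Let $\bar u,\bar v$ be the polynomial parts of $u,v$ with respect to $x$. To find them, it suffices to work with $k$ terms of each series. Then $f-\bar uP-\bar vQ$ has degree $<n$ in $x$ and degree $<\max(l,2d)$ in $y$.

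Repeating this with the roles of $x$ and $y$ exchanged, we reach degree $<d$ in $y$ and degree $<2n$ in $x$. So the $N$ stated monomials span $A$, and they form a basis. All steps are linear in $f$. □

It follows that $\operatorname{coker}S\to A$ is surjective. Regularity gives $R\neq 0$, and $\dim\operatorname{coker}S=\deg R\le N$. Therefore this map is an isomorphism of $\mathbb K[y]$-modules.

### 2.3. The structure of the quotient

The following is part of Lazard's structure theorem [13].

**LEMMA 4.** *There are monic $a_0,a_1,\ldots\in\mathbb K[y]$ with $a_{i+1}\mid a_i$, and $f_i\in\mathbb K[y][x]$ monic of degree $i$ in $x$, such that*

$$I=\bigoplus_{i\ge0}\mathbb K[y]\,a_if_i,\qquad A=\bigoplus_{i\geq 0}\bigl(\mathbb K[y]/(a_i)\bigr)f_i.$$

**Proof.** Let $a_i$ generate the ideal of coefficients of $x^i$ in the elements of $I$ of degree $\le i$ in $x$. We have $a_0\ne0$ and $a_{i+1}\mid a_i$. Choose any $g_i\in I$ of degree $i$ with leading coefficient $a_i$. The $g_i$ form a basis of $I$ over $\mathbb K[y]$.

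We show by induction that $a_i$ divides $g_i$. This is clear for $i=0$. The polynomial $(a_i/a_{i+1})g_{i+1}-xg_i$ is a combination of $g_0,\ldots,g_i$, all of which are divisible by $a_i$. Hence $a_{i+1}\mid g_{i+1}$. Now take $f_i:=g_i/a_i$. □

So the $a_i$ are the invariant factors of $S$, and

$$\sum_i\deg a_i=N,\qquad \deg a_i\le \frac N{i+1}. \tag{2}$$

For every $c\in\bar{\mathbb K}$, one of $P(x,c)$ and $Q(x,c)$ has degree $n$. This shows that $a_n=1$. We write

$$B_i:=\bigoplus_{k<i}\bigl(\mathbb K[y]/(a_k)\bigr)f_k$$

for the image in $A$ of the polynomials of degree $<i$ in $x$.

## 3. Multipoint evaluation over an arbitrary field

### 3.1. Deforming a grid

Let $s\geq 2$ and fix distinct $\gamma_0,\ldots,\gamma_{b-1}\in\mathbb K$. Put

$$w(z):=\prod_{i<b}(z-\gamma_i),\qquad L:=s(b-1)+1,\qquad \Lambda:=\mathbb K[\varepsilon]/(\varepsilon^L).$$

Let $V\subseteq\Lambda[z_1,\ldots,z_s]$ be the module of polynomials of degree $<b$ in each variable. Let $U\subseteq V$ consist of those of total degree $<b$. We index our evaluation points $\xi_k\in\mathbb K^s$ by

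$$\Sigma:=\{k\in\mathbb N^s:k_1+\cdots+k_s<b\}.$$

For $0\le j\le s$ and $k\in\Sigma$, define $p_j(k)\in\Lambda^s$ by

$$p_j(k)_i:=\begin{cases}\gamma_{k_i}+\varepsilon\,(\xi_{k,i}-\gamma_{k_i})&\text{if }i\le j,\\ \gamma_{k_i}&\text{if }i>j.\end{cases}$$

Let $E_j:V\to\Lambda^\Sigma$ be evaluation at the points $p_j(k)$. We need three subroutines.

**Interpolation.** The map $E_0$ is evaluation on part of a grid, which we do one variable at a time. Its restriction to $U$ is bijective. Indeed, use the Newton basis $\prod_i\prod_{l<k_i}(z_i-\gamma_l)$ with $k\in\Sigma$. In this basis, the matrix is a tensor product of invertible lower triangular matrices, restricted to the downward closed set $\Sigma$. Its inverse $J_0:\Lambda^\Sigma\to U$ is the restriction of the tensor product of their inverses. Both $E_0$ and $J_0$ take $O(sb^{s+1})$ operations in $\Lambda$.

Since $E_j\equiv E_0$ modulo $\varepsilon$, the restriction of $E_j$ to $U$ is also bijective. Its inverse is

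$$J_j=\sum_{l<L}(\mathrm{Id}-J_0E_j)^l\,J_0. \tag{3}$$

**Reduction.** For $1\le i\le s$, let $u_{j,i}:=J_j\bigl((w(p_j(k)_i))_{k\in\Sigma}\bigr)\in U$. Then $u_{j,i}$ is divisible by $\varepsilon$, and $w(z_i)-u_{j,i}$ vanishes at all the points $p_j(k)$.

Let $f\in\Lambda[z_1,\ldots,z_s]$ have total degree $<(s+1)b$. Successive divisions by $w(z_1),\ldots,w(z_s)$ give

$$f=f_0+\sum_iq_i\,w(z_i),\qquad f_0\in V,\quad \deg q_i\le\deg f-b.$$

Replace $f$ by $f_0+\sum_iq_iu_{j,i}$ and repeat the process on the second summand. The values at the $p_j(k)$ do not change and the total degree does not increase. Each round gains a factor $\varepsilon$. After $L$ rounds we obtain an element $\rho_j(f)\in V$ that agrees with $f$ at all the $p_j(k)$.

**Moving one coordinate.** For $1\le j\le s$, let

$$D_j:=J_{j-1}\bigl((p_j(k)_j-p_{j-1}(k)_j)_{k\in\Sigma}\bigr)\in U.$$

The substitution $z_j\mapsto z_j+D_j$ sends $p_{j-1}(k)$ to $p_j(k)$. Given $f\in V$, we carry out this substitution by Horner's rule in $z_j$, applying $\rho_{j-1}$ after each multiplication. All products have total degree at most $(s+1)(b-1)$. Denoting the result by $T_j(f)\in V$, we have $E_j=E_{j-1}T_j$, whence

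$$E_j=E_0T_1\cdots T_j. \tag{4}$$

Once $D_j$ and the $u_{j-1,i}$ are known, applying $T_j$ involves no evaluation or interpolation. The costs of the $s$ moves therefore add up instead of multiplying.

---

**Algorithm 1**
**Input:** $F\in\mathbb K[z_1,\ldots,z_s]$ of degree $<b$ in each variable, and points $(\xi_k)_{k\in\Sigma}$
**Output:** $(F(\xi_k))_{k\in\Sigma}$

1. For $j=1,\ldots,s$, compute $u_{j-1,1},\ldots,u_{j-1,s}$ and $D_j$, using (3) and (4) with $j-1$ in place of $j$
2. Compute $E_s(F)$ using (4)
3. Lift its entries to polynomials of degree $<L$ in $\varepsilon$ and return their values at $\varepsilon=1$

---

**PROPOSITION 5.** *A polynomial $F\in\mathbb K[z_1,\ldots,z_s]$ of degree $<b$ in each variable can be evaluated at any $M$ points of $\mathbb K^s$ using*

$$(M+b^s)\,b^{O(1)}s^{O(s)}$$

*operations. The computation consists of a part that depends only on the points, followed by a straight-line program that is linear in $F$.*

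**Proof.** The total degree of $F$ is less than $L$. So $F(p_s(k))$ has degree $<L$ as a polynomial in $\varepsilon$, and nothing is lost by truncation. Its value at $\varepsilon=1$ is $F(\xi_k)$. Thus Algorithm 1 is correct.

Every polynomial that occurs has at most $((s+1)b)^sL$ coefficients in $\mathbb K$. Call a product of two such polynomials, a division by some $w(z_i)$, or an application of $E_0$ or $J_0$ a *basic step*. A basic step costs $(sb)^{O(1)}((s+1)b)^s$. The numbers of basic steps are:

- $O(sL)$ for a reduction;
- $O(bsL)$ for $T_j$;
- $O(bs^2L)$ for $E_j$;
- $O(bs^2L^2)$ for $J_j$.

Step 1 performs $s(s+1)$ interpolations. So Algorithm 1 costs $b^s\,b^{O(1)}s^{O(s)}$ in total.

Finally, $|\Sigma|=\binom{b-1+s}{s}\ge b^s/s!$. We split the $M$ points into at most $1+M\,s!/b^s$ batches, padding the last one. Steps 2 and 3 are linear in $F$. □

### 3.2. Large reductions and projections

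Elements of $A$ are represented by their normal forms. Linear forms on $A$ are represented by their values on the basis of Lemma 3.

**PROPOSITION 6.** *Let $a\in A$ and let $k,l\ge1$ satisfy $kl\preccurlyeq N$. Each of the following tasks can be done in time $\preccurlyeq N$.*

*(a) Given $f\in\mathbb K[x,y]$ with $\deg_xf<k$ and $\deg_yf<l$, compute $fa\in A$.*

*(b) Given a linear form $\lambda$ on $A$, compute $\lambda(a\,x^iy^j)$ for all $i<k$ and $j<l$.*

**Proof.** Write the exponents of $f$ in base $b$. This gives

$$f=F(x,x^b,x^{b^2},\ldots,y,y^b,y^{b^2},\ldots),$$

where $F$ has degree $<b$ in each of $s:=\max(2,\lceil\log_bk\rceil+\lceil\log_bl\rceil)$ variables. We have $b^s\preccurlyeq N$ and $s=O(\sqrt{\log N/\log\log N})$. In particular, $s^{O(s)}\preccurlyeq1$.

By binary powering and Lemma 3, compute the normal forms $g_1,\ldots,g_s$ of the arguments of $F$. The polynomial $F(g_1,\ldots,g_s)$ is congruent to $f$ modulo $I$. It has degree $<2sbn$ in $x$ and degree $<sbd$ in $y$.

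Evaluate the $g_i$ on a grid of size $2sbn\times sbd$. Evaluate $F$ at the resulting $s^2b^2N$ points by Proposition 5, and interpolate. Then multiply by $a$ and take the normal form. This proves (a).

After a precomputation, the whole procedure is a straight-line program that is linear in $f$. Its transpose solves (b). □

## 4. The normal case

### 4.1. Euclid's algorithm with values in $\mathbb K(y)/\mathbb K[y]$

Fix a linear form $\lambda$ on $A$. For $f\in A$, let

$$\chi(f):=\sum_{l\ge0}\lambda(y^lf)\,y^{-l-1}\in\mathbb K(y)/\mathbb K[y].$$

This map is $\mathbb K[y]$-linear. If $mf=0$ with $0\neq m\in\mathbb K[y]$, then $\chi(f)\in m^{-1}\mathbb K[y]/\mathbb K[y]$. In that case $\chi(f)$ is recovered from its first $\deg m$ coefficients with one multiplication.

Orthogonality will refer to the bilinear form $(f,g)\mapsto\lambda(fg)$. We say that $\lambda$ is *normal* if this form is non-degenerate on each of $B_1,\ldots,B_n$.

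We use the classical three-term recurrence for orthogonal polynomials, which is the normal case of Euclid's algorithm. Starting from $\pi_{-1}:=0$ and $\pi_0:=1$, we construct polynomials $\pi_j\in\mathbb K[y][x]$ that are monic of degree $j$ in $x$. Put

$$r_j(i):=\chi(x^i\pi_j),\qquad h_j:=r_j(j),$$

and let $c_j$ be the monic denominator of the *pivot* $h_j$. *Step $j$* looks for $\beta_j,\alpha_j\in\mathbb K[y]$ such that, in $\mathbb K(y)/\mathbb K[y]$,

$$\beta_jh_{j-1}=h_j,\qquad \alpha_jh_j=r_j(j+1)-\beta_jr_{j-1}(j). \tag{5}$$

For $j=0$ we omit the first equation and take $\beta_0:=0$. We choose any solution $\beta_j$, and then any solution $\alpha_j$. If both exist, the step *succeeds* and we set

$$\pi_{j+1}:=(x-\alpha_j)\pi_j-\beta_j\pi_{j-1}.$$

**LEMMA 7.** *Assume that steps $0,\ldots,j-1$ have succeeded.*

*(a) The polynomial $\pi_j$ is orthogonal to $B_j$, and $c_j\mid a_j$.*

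*(b) Suppose that $c_i=a_i$ for all $i<j$. Then the form is non-degenerate on $B_j$, and $a_j\pi_j=0$ in $A$. Moreover, the form is non-degenerate on $B_{j+1}$ if and only if $c_j=a_j$.*

*(c) If $c_i=a_i$ for all $i\le j$, then step $j$ succeeds.*

**Proof.** (a) Orthogonality means that $r_j(i)=0$ for $i<j$. We have

$$r_{j+1}(i)=r_j(i+1)-\alpha_jr_j(i)-\beta_jr_{j-1}(i). \tag{6}$$

By induction, the right hand side vanishes for $i<j-1$. By (5), it vanishes for $i=j-1$ and $i=j$. Orthogonality gives $h_j=\chi(f_j\pi_j)$. Since $a_jf_j=0$ in $A$, we get $c_j\mid a_j$.

(b) We use induction on $j$. The form is non-degenerate on $B_j$: this is trivial for $j=0$, and otherwise it is the last assertion of (b) for $j-1$. The element $a_j\pi_j=a_j(\pi_j-f_j)$ of $A$ lies in $B_j$ and is orthogonal to $B_j$. So it is zero.

Now $\pi_j$ generates $B_{j+1}/B_j\cong\mathbb K[y]/(a_j)$. Hence $B_{j+1}$ is the orthogonal direct sum of $B_j$ and $\mathbb K[y]\pi_j\cong\mathbb K[y]/(a_j)$. An element $t\pi_j$ with $t\in\mathbb K[y]$ is orthogonal to the second summand if and only if $\chi(t\pi_j^2)=th_j$ vanishes. This proves the last assertion.

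(c) For $i\le j$, the pivot $h_i$ generates $a_i^{-1}\mathbb K[y]/\mathbb K[y]$. By (b), this module contains all values of $r_i$. This settles the case $j=0$.

For $j>0$, the first equation of (5) is solvable because $a_j\mid a_{j-1}$. Any solution satisfies $a_{j-1}\mid a_j\beta_j$. So $a_j$ annihilates the right hand side of the second equation, which is therefore solvable too. □

In particular, if $\lambda$ is normal, then steps $0,\ldots,n-1$ succeed and $c_j=a_j$ for all $j<n$.

### 4.2. Most linear forms are normal

No assumption is made here on the multiplicities of the common zeros or on the characteristic. The essential point is that $A$ is a complete intersection.

**LEMMA 8.** *If the $N$ coordinates of $\lambda$ are drawn independently from $\Omega$, then $\lambda$ is normal with probability at least $1/2$.*

**Proof.** The Gram determinant of the form on $B_i$ is a polynomial of degree at most $N$ in $\lambda$. By the Schwartz–Zippel lemma, it suffices to show that each of these $n$ polynomials is non-zero.

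For this, we may assume that $\mathbb K$ is algebraically closed. The algebra $A$ is the product of its primary parts with respect to $y$, and each $B_i$ splits accordingly. We treat one part, say the one at $y=0$.

Apply the proof of Lemma 4 over $\mathbb K[[y]]$. Then $a_k=y^{e_k}$ with $e_0\ge e_1\ge\cdots$. We may choose $f_{k+1}=xf_k$ whenever $e_{k+1}=e_k$. For indices $k,l$ with $e_k,e_l>0$, put

$$M_{k,l}:=\lambda(y^{e_k-1}f_kf_l).$$

The radical of the form on $B_i$ is a $\mathbb K[y]$-module. If it is non-zero, then it contains a non-zero element annihilated by $y$. Such an element is a $\mathbb K$-linear combination of the $y^{e_k-1}f_k$ with $k<i$ and $e_k>0$. It is automatically orthogonal to $yB_i$. Hence the form is non-degenerate on $B_i$ if and only if the matrix $(M_{k,l})_{k,l<i}$ is invertible.

If $e_k>e_l$, then $y^{e_k-1}f_l=0$, so $M_{k,l}=0$. Thus $M$ is block triangular, with one diagonal block for each run of equal exponents. Consider a run of length $\rho$ that starts at index $t$. Its block is the Hankel matrix

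$$(v_{k+l})_{k,l<\rho},\qquad v_i:=\lambda(y^{e_t-1}f_t^2\,x^i).$$

It remains to show, for each $1\le j\le\rho$, that the leading $j\times j$ minor of this block is non-zero for some $\lambda$.

A zero-dimensional complete intersection is Gorenstein [4, chapter 21]. So there is a $\lambda_0$ whose bilinear form is non-degenerate on the whole algebra. For $\lambda_0$, the block is invertible. Therefore $\sum_iv_ix^{-i-1}$ is a rational function whose reduced denominator $\varphi$ has degree at least $\rho$.

Replacing $\lambda_0$ by $f\mapsto\lambda_0(Gf)$ with $G\in\mathbb K[x]$, we can turn this rational function into any proper fraction $C/\varphi$. Choose a monic $\psi$ of degree $j$ that is coprime to $\varphi$. Choose $C,C'$ with $C\psi-C'\varphi=1$, $\deg C<\deg\varphi$, and $\deg C'<j$. Then

$$\frac C\varphi=\frac{C'}\psi+O(x^{-2j}).$$

The fraction $C'/\psi$ is reduced and its denominator has degree $j$. So its leading $j\times j$ Hankel minor is non-zero. That minor involves only the first $2j-1$ coefficients, which are shared by $C/\varphi$. □

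### 4.3. The half-gcd algorithm with decreasing precision

The polynomials $\pi_j$ are too large to be written down. We only keep their normal forms in $A$, and we update these at the ends of blocks of steps.

Suppose that a monic $m\in\mathbb K[y]$ annihilates $\pi_{j-1}$ and $\pi_j$ in $A$. Then all later sequences $r_i$ take their values in $m^{-1}\mathbb K[y]/\mathbb K[y]\cong\mathbb K[y]/(m)$. Testing and solving (5), and finding a denominator, take a bounded number of extended gcds. So they cost $\tilde O(\deg m)$. We choose solutions of degree $<\deg m$.

The *transition matrix* of $k$ consecutive steps is

$$\begin{pmatrix}0&1\\-\beta_{j+k-1}&x-\alpha_{j+k-1}\end{pmatrix}\cdots\begin{pmatrix}0&1\\-\beta_j&x-\alpha_j\end{pmatrix}\ \bmod m.$$

It has degree at most $k$ in $x$. By (6), it acts on the pair $(r_{j-1},r_j)$, with $x$ as the shift operator. Consequently, these $k$ steps depend only on the values $r_{j-1}(i)$ and $r_j(i)$ with $j-1\le i<j+2k$.

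The half-gcd recursion for the normal case [8, Algorithm 1] therefore applies over $\mathbb K[y]/(m)$:

1. Do the first half of the steps recursively.
2. Update the two sequences by a middle product.
3. Do the second half recursively.
4. Multiply the two transition matrices.

Divisions occur only at the leaves, where we solve (5). This yields the transition matrix and all the $\alpha_i,\beta_i,c_i$ of the block, or detects a step that does not succeed, in time $\tilde O(k\deg m)$.

---

**Algorithm 2**
**Input:** a regular pair $P,Q$
**Output:** $a_0,\ldots,a_{n-1}$, or "fail"

1. Draw $\lambda$ at random. Compute $\lambda(y^l)$ for $l<2N$, and deduce the denominator $m$ of $\chi(1)$ by rational reconstruction
2. Let $j:=0$ and $(u,v):=(0,1)\in A^2$
3. While $j<n$, do the following:
   - (a) If $mu\ne0$ or $mv\ne0$, then fail
   - (b) Let $j':=\min(n,\,b\max(j,1))$. Compute $\chi(x^iu)$ and $\chi(x^iv)$ for $i<2j'$
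   - (c) Perform steps $j,\ldots,j'-1$ by the half-gcd recursion modulo $m$, and fail if one of them does not succeed
   - (d) Apply the transition matrix to $(u,v)\in A^2$. Let $m:=c_{j'-1}$ and $j:=j'$
4. If $\deg c_0+\cdots+\deg c_{n-1}=N$, then return $c_0,\ldots,c_{n-1}$. Otherwise fail

---

**PROPOSITION 9.** *Algorithm 2 runs in time $\preccurlyeq N$. It fails with probability at most $1/2$, and otherwise its output is correct.*

**Proof.** Step 1 computes $c_0$ exactly, because $c_0\mid a_0$ has degree at most $N$.

We claim that $(u,v)=(\pi_{j-1},\pi_j)$ in $A$ at the start of each iteration. Indeed, once test 3(a) is passed, $m$ annihilates $u$ and $v$. So the computations modulo $m$ in 3(b)–(d) are exact, which proves the claim by induction.

By Lemma 7(a), every $c_i$ that is computed divides $a_i$. In view of (2), the test in step 4 is passed only if $c_i=a_i$ for all $i<n$. Hence any output is correct.

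If $\lambda$ is normal, then all steps succeed and $c_i=a_i$. By Lemma 7(b), $m=a_{\max(j-1,0)}$ annihilates both $\pi_{j-1}$ and $\pi_j$. So no test fails, and Lemma 8 gives the probability bound.

For the cost, note that $m\mid a_{\max(j-1,0)}$ holds whatever $\lambda$ is. By (2),

$$j'\deg m\le b\max(j,1)\cdot\frac N{\max(j,1)}=bN.$$

Therefore:

- steps 1 and 3(b) take time $\preccurlyeq N$, by Proposition 6(b);
- steps 3(a) and 3(d) take time $\preccurlyeq N$, by Proposition 6(a);
- step 3(c) takes time $\tilde O(bN)$.

There are at most $1+\log_bn$ iterations. □

## 5. The general case

### 5.1. Resultants and Smith forms

**Proof of Theorem 1.** First compute $g:=\gcd(P,Q)$. If $\deg_xg>0$, then $R=0$. Otherwise, dividing $P$ and $Q$ by $g\in\mathbb K[y]$ divides $S$ by $g$. So we may assume that $P$ and $Q$ are coprime, and we let $d$ be their new maximal degree in $y$. If $d=0$, then a univariate resultant finishes the computation.

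Since $n$ and $d$ are the true maximal degrees, the homogenized forms have no common factor. So they have at most $N$ common zeros. Draw $x_0,y_0\in\Omega$ until no common zero has $x=x_0$ or $y=y_0$. This is tested by two univariate resultants, of formal degrees $d$ and $n$, one of which is $R(y_0)$. The expected number of trials is $O(1)$. The pair

$$\tilde P:=x^ny^d\,P(x_0+1/x,\;y_0+1/y),\qquad \tilde Q:=x^ny^d\,Q(x_0+1/x,\;y_0+1/y)$$

is regular. It is computed in time $\tilde O(N)$ by Taylor shifts and reversals. We repeat Algorithm 2 on this pair until it returns the invariant factors $\tilde a_0,\ldots,\tilde a_{n-1}$.

Up to multiplication by constant invertible matrices, the Sylvester matrix of $\tilde P,\tilde Q$ is $y^dS(y_0+1/y)$. So its local Smith form at $1/(c-y_0)$ agrees with that of $S$ at $c$, for every $c\ne y_0$. Moreover, $S(y_0)$ is invertible. For a monic polynomial $a$, put

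$$a^*(y):=(y-y_0)^{\deg a}\,a\bigl(1/(y-y_0)\bigr),$$

so that $a^*(y_0)=1$. Then the invariant factors of $S$ are $\tilde a_0^*,\ldots,\tilde a_{n-1}^*,1,\ldots,1$, up to scalars, and

$$R=R(y_0)\,\tilde a_0^*\cdots\tilde a_{n-1}^*.$$

By (2), these conversions take time $\tilde O(N)$. □

**COROLLARY 10.** *Let $P,Q\in\mathbb K[x,y_1,\ldots,y_k]$ have maximal degree $n\geq 1$ in $x$, and degree at most $d\geq 1$ in each $y_i$. Let $D:=(2nd+1)^k$ be the size of the dense representation of their resultant in $x$. This resultant can be computed in expected time $D^{1+o(1)}$.*

**Proof.** Substitute $y_i:=y^{(2nd+1)^{i-1}}$. The inputs get degree at most $(D-1)/(2n)$ in $y$, and distinct monomials of the resultant remain distinct. Now apply Theorem 1. □

### 5.2. Gcds in all fibres

**Proof of Theorem 2.** Every root of $R$ is a root of $a_0$, and $a_n=1$. So it is a root of exactly one $\tau_k$. The formula for the gcd follows from the statement about ideals by specialization.

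Assume first that the pair is regular; here we do not use that $P$ is monic. Consider a run of Algorithm 2 that does not fail. By Lemma 7(b), we have $a_k\pi_k\in I$ for all $k\le n$.

Modulo $\tau_k$, the polynomial $a_i$ is zero for $i<k$ and is a unit for $i\ge k$. By Lemma 4, the quotient of $(\mathbb K[y]/(\tau_k))[x]$ by $(P,Q)$ is thus free of rank $k$. The ideal $(P,Q)$ of this ring contains the monic polynomial $\pi_k$ of degree $k$, so it is generated by it. We take $G_k:=\pi_k\bmod\tau_k$.

To compute these polynomials, treat each range $2^t\le k<2^{t+1}$ separately. The $\tau_k$ in such a range are pairwise coprime and divide $a_{2^t-1}$. So their product $\tau$ has degree at most $N/2^t$. The $\alpha_i$ and $\beta_i$ have total size $\preccurlyeq N$. We reduce those with $i<2^{t+1}$ modulo $\tau$, and then modulo all the $\tau_k$ by remainder trees. This takes time $\preccurlyeq N$. For each $k$, binary splitting then gives the transition matrix of the first $k$ steps modulo $\tau_k$, and hence $G_k$. This takes time $\tilde O(k\deg\tau_k)$, and $\sum_kk\deg\tau_k\le N$.

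In general, we apply this to the regular pair $\tilde P,\tilde Q$ of section 5.1. We discard the powers of $y$ in the moduli, which correspond to the original fibre $y=\infty$. We regard each generator as a binary form of degree $k$ and undo the two changes of variable. This takes Taylor shifts, reversals, and modular inversions, of total cost $\tilde O(N)$.

The resulting form defines the same subscheme of the projective line over $\mathbb K[y]/(\tau_k)$ as $P$ and $Q$. Since $P$ is monic of degree $n$, this subscheme does not meet $x=\infty$. So the coefficient of $x^k$ in the form is a unit, and dividing by it gives $G_k$. □

## Bibliography

[1] R. Andrews, M. Kumar, and S. S. Rai. Modular composition & polynomial GCD in the border of small, shallow circuits. arXiv:2511.05035, 2025.

[2] R. P. Brent, F. G. Gustavson, and D. Y. Y. Yun. Fast solution of Toeplitz systems of equations and computation of Padé approximants. *J. Algorithms*, 1(3):259–295, 1980.

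[3] P. Bürgisser, M. Clausen, and M. A. Shokrollahi. *Algebraic Complexity Theory*. Springer, 1997.

[4] D. Eisenbud. *Commutative Algebra with a View Toward Algebraic Geometry*. Springer, 1995.

[5] W. Eberly, M. Giesbrecht, and G. Villard. On computing the determinant and Smith form of an integer matrix. In *Proc. FOCS*, 2000.

[6] J. von zur Gathen and J. Gerhard. *Modern Computer Algebra*. Cambridge University Press, 3rd edition, 2013.

[7] M. Giesbrecht, A. Jamshidpey, and É. Schost. Fast deterministic normal bases and circulant polynomial determinants. arXiv:2607.00313, 2026.

[8] J. van der Hoeven. Optimizing the half-gcd algorithm. arXiv preprint, December 2022.

[9] J. van der Hoeven and G. Lecerf. Fast computation of generic bivariate resultants. *J. Complexity*, 62, 2021.

[10] R. Moenck. Fast computation of GCDs. In *Proc. STOC*, 1973.

[11] E. Kaltofen and B. D. Saunders. On Wiedemann's method of solving sparse linear systems. In *Proc. AAECC-9*, 1991.

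[12] K. S. Kedlaya and C. Umans. Fast polynomial factorization and modular composition. *SIAM J. Comput.*, 40(6):1767–1802, 2011.

[13] D. Lazard. Ideal bases and primary decomposition: case of two variables. *J. Symbolic Comput.*, 1(3):261–270, 1985.

[14] G. Moroz and É. Schost. A fast algorithm for computing the truncated resultant. In *Proc. ISSAC*, 2016.

[15] A. Schönhage. Schnelle Berechnung von Kettenbruchentwicklungen. *Acta Informatica*, 1(2):139–144, 1971.

[16] C. Pernet, H. Signargout, and G. Villard. High-order lifting for polynomial Sylvester matrices. *J. Complexity*, 80, 2024.

[17] V. Shoup. Fast construction of irreducible polynomials over finite fields. *J. Symbolic Comput.*, 17(5):371–391, 1994.

[18] V. Strassen. Vermeidung von Divisionen. *J. Reine Angew. Math.*, 264:184–202, 1973.

[19] G. Villard. On computing the resultant of generic bivariate polynomials. In *Proc. ISSAC*, 2018.

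[20] G. Villard. Elimination ideal and bivariate resultant over finite fields. In *Proc. ISSAC*, 2023. arXiv:2302.08891.
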